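\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[theorem]
\newtheorem{lemma}[theorem]{Lemma}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\ceil}[1]{\lceil #1\rceil}
\newcommand{\floor}[1]{\lfloor #1\rfloor}
\newcommand{\step}[1]{\medskip\noindent\textbf{[#1]}}
\newcommand{\ppart}[1]{\smallskip\noindent[#1]}

\title{Logarithmic-Depth Circuits for\\ Integer Division with Quasi-Linear Size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two $n$-bit integers can be multiplied by a Boolean circuit of depth $O(\log n)$ and size $M(n)=O(n\log n\log\log n)$. For division, the constructions known since the 1980s force a choice. One can have depth $O(\log n)$ with size $n^{1+\epsilon}$ (H\aa stad and Leighton), or size $O(M(n))$ with depth $O(\log n\log\log n)$ (Reif and Tate).

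In this paper, we show that division has circuits of logarithmic depth and quasi-linear size. For every fixed $\epsilon>0$, we obtain depth $O(\log n)$ with size $O(M(n)\log^{\epsilon}n)=O(n\log^{1+2\epsilon}n)$. We also obtain size $O(M(n))$ with depth $O(\log n\log\log\log n)$. The circuits have fan-in two and can be constructed in polynomial time.

Our approach is to cut Newton's iteration into a few stages and to run each stage separately at many evaluation points, with no communication among the points inside a stage. Two new tools keep the resulting blow-up in size small. One is Chinese remaindering in logarithmic depth and size $n^{1+o(1)}$. The other is a representation of real numbers by algebraic integers in which the iteration needs neither carries nor rounding.
\end{abstract}

\section{Introduction}

We give Boolean circuits that divide one $n$-bit integer by another in depth $O(\log n)$ and size $n\log^{O(1)}n$. This depth is optimal, since an output bit can depend on every input bit. Circuits with both properties have long been known for addition and subtraction \cite{Wegener} and, by the work of Sch\"onhage and Strassen \cite{SS}, for multiplication. Division has remained the exception among the four basic operations.

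Let $M(n)$ be the size of a logarithmic-depth multiplier. Newton's iteration reduces division to multiplication, and multiplication reduces back to division \cite{AHU}, so $M(n)$ is the natural target for the size. The iteration meets this target, but its depth is $\Theta(\log^2 n)$. Reif \cite{Reif} lowered the depth to $O(\log n\log\log n)$ with polynomial size. Beame, Cook and Hoover \cite{BCH} then reached depth $O(\log n)$ by Chinese remaindering, again with polynomial size. Later work made logarithmic-depth division more uniform \cite{CDL,HAB}.

Two lines of work reduced the size. H\aa stad and Leighton \cite{HL} obtained size $O(n^{1+\epsilon})$ with depth $O(\epsilon^{-2}\log n)$; see also Shankar and Ramachandran \cite{SR}. Reif and Tate \cite{RT} obtained size $O(M(n))$ with depth $O(\log n\log\log n)$ by using iterations of high order. To our knowledge, it has been open since then whether depth $O(\log n)$ is compatible with quasi-linear size, or even with size $n^{1+o(1)}$. For power series, where there are no carries, Bini and Pan \cite{BP} gave a reciprocal algorithm with $O(\log n\log^* n)$ parallel arithmetic steps and the work of a multiplication. Their method does not apply directly to integers, for a reason explained below.

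\paragraph{Our Contributions.} We answer the question above affirmatively. For every fixed $\epsilon>0$, we obtain: \textbf{(1)} division circuits of optimal $O(\log n)$ depth whose size is within a $\log^\epsilon n$ factor of $M(n)$; \textbf{(2)} division circuits of size $O(M(n))$ and depth $O(\log n\log\log\log n)$; and \textbf{(3)} circuits of depth $O(\log n)$ and size $O(n\,2^{\log^\epsilon n})$ for conversion to and from residues modulo small primes. The first two are the ends of a single trade-off (Theorem~\ref{thm:main}). We do not obtain size $O(M(n))$ and depth $O(\log n)$ in the same circuit. Table~\ref{tab:summary} compares our bounds with earlier ones.

\paragraph{Major Techniques.} A Newton step doubles the number of correct bits of a reciprocal using two multiplications. Each multiplication ends with an inverse FFT and a propagation of carries. These act as a global synchronization, and the iteration pays for one in each of its $\log n$ steps.

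Ahmad, Chowdhury, Das, Ganapathi, Gregory and Javanmard \cite{ACDGGJ} faced the same obstacle when they parallelized Strassen's algorithm and the FFT in the binary-forking model. Their remedy is \textbf{\textit{single-point computation in stages}}. It synchronizes at only a few chosen levels of a recursion and computes each value on its own in between. This causes a blow-up in work, so the levels are spaced to make the blow-up fit into the room left by the smaller subproblems. We adapt this idea to Newton's iteration. Within a stage, we carry out the iteration \emph{exactly} in a ring that maps to the reals, and we compute the image of the result at each evaluation point separately. A stage that ends with $n/s$ correct bits can afford a blow-up of $s$.

If we never round the iterate, and each step reads only the bits of the divisor that it needs, then the iterate is longer than its useful part by only a logarithmic factor. For power series, this observation goes back to Bini and Pan \cite{BP}. For integers, the usual encoding as polynomials spoils it: when the precision grows by a factor $k$, the degree and the length of the coefficients \emph{both} grow by that factor. We avoid this double growth in two ways.

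In the first stage, the points are small primes. The iteration is then cheap, and the cost lies in Chinese remaindering, as in \cite{HL}. We evaluate the product tree of the primes in stages. Each stage has its own variable, which is left in the evaluation domain while the later stages run. The blow-up is $2^{\log^\epsilon n}$.

The second stage multiplies the precision by about $2^{\sqrt{\log n}}$, which makes room for the first. It works in $\Z[z]/(z^L+2^bz-1)$, where the degree cannot grow. The real root of this trinomial is extremely close to $2^{-b}$, so conversion to and from binary splits into small independent problems. The $2$-adic roots are close to roots of unity, so one DFT and further small problems diagonalize the ring. The blow-up is polylogarithmic. A few short stages in the style of Reif and Tate \cite{RT} then bring the size down to the stated bounds.

Several other ingredients come from earlier work. Splitting one variable into several is the inverse Kronecker substitution used by Kedlaya and Umans \cite{KU}. Computing remainders from fractional parts by a transposed product tree follows \cite{BLS,Bernstein}. Small polynomials evaluated at a special root have been used to represent \emph{residues} in \cite{BIP,HvdH}. Our small independent problems are solved with the power series composition algorithm of Kinoshita and Li \cite{KL}.

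\begin{table}[t]
\centering
\begin{tabular}{|l|l|l|l|}
\hline
Circuit & Size & Depth & Result\\ \hline
\multicolumn{4}{|l|}{\textbf{Division}}\\ \hline
Newton's iteration \cite{AHU} & $O(M(n))$ & $O(\log^2 n)$ & \\
Beame--Cook--Hoover \cite{BCH} & $n^{O(1)}$ & $O(\log n)$ & \\
H\aa stad--Leighton \cite{HL} & $O(n^{1+\epsilon})$ & $O(\log n)$ & \\
Reif--Tate \cite{RT} & $O(M(n))$ & $O(\log n\log\log n)$ & \\
$\star$ \textsc{Div-D} & $O(M(n)\log^{\epsilon}n)$ & $O(\log n)$ & Cor.~\ref{cor:main}\\
$\star$ \textsc{Div-S} & $O(M(n))$ & $O(\log n\log\log\log n)$ & Cor.~\ref{cor:main}\\ \hline
\multicolumn{4}{|l|}{\textbf{Chinese Remaindering}}\\ \hline
H\aa stad--Leighton \cite{HL} & $O(n^{1+\epsilon})$ & $O(\log n)$ & \\
$\star$ \textsc{CRT-Stages} & $O(n\,2^{\log^{\epsilon}n})$ & $O(\log n)$ & Th.~\ref{thm:crt}\\ \hline
\end{tabular}
\caption{Bounds for $n$-bit operands, with new circuits marked $\star$. Here $\epsilon>0$ is any constant, and one may take $M(n)=n\log n\log\log n$.}
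\label{tab:summary}
\end{table}

\paragraph{Circuit Model.} Circuits consist of Boolean gates of fan-in two. The \emph{size} is the number of gates, and the \emph{depth} is the length of a longest path. Our circuits are P-uniform, as are those of \cite{BCH,HL}: every hard-wired constant is computable in polynomial time from its definition. (The circuits of \cite{RT} are logspace-uniform.) Logarithms are binary, $\Ot$ hides a fixed power of the logarithm of the operand length, and operand lengths are assumed to be large.

We let $M$ be any function for which multiplication has P-uniform circuits of size $O(M(n))$ and depth $O(\log n)$. We assume that $M(n)/n$ is nondecreasing, that $M(tn)=O(t^2M(n))$ for $t\ge1$, and that $M(n)=O(n\log n\log\log n)$. By \cite{SS}, the function $n\log n\log\log n$ qualifies.

\paragraph{Basic Circuits.} We use the following standard facts.
\begin{enumerate}[label=(F\arabic*),itemsep=2pt]
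\item The sum of $r$ integers of $B$ bits takes size $O(r(B+\log r))$ and depth $O(\log(rB))$ \cite{Wegener}. If $|e_s|<2^{rb}$ for all $s$, then in $\sum_s e_s2^{bs}$ the terms with the same sign and the same $s\bmod r$ occupy disjoint bits. So this sum reduces to a sum of $2r$ integers. We call this \emph{packing}.
\item The product of $r$ integers of $B$ bits, and division with remainder of $B$-bit integers, take size $(rB)^{O(1)}$ and depth $O(\log(rB))$ \cite{BCH}.
\item Reducing an $O(B)$-bit integer by a \emph{fixed} modulus takes size $O(M(B))$ and depth $O(\log B)$, using a precomputed reciprocal. Consider two polynomials in at most two variables, with exponents in a box of $T$ points and coefficients of $B\ge\log T$ bits. By Kronecker substitution, their product takes size $O(M(TB))$ and depth $O(\log(TB))$.
\item Call an element $\omega$ of a commutative ring $A$ a \emph{$T$-th root} if $\omega^T=1$ and both $T$ and $\omega^i-1$ are units for $0<i<T$. The DFT is then a ring isomorphism $A[w]/(w^T-1)\to A^T$. Since $it=\binom{i+t}2-\binom i2-\binom t2$, the DFT and its inverse each reduce to one product of polynomials of degree below $2T$ and $O(T)$ multiplications by constants \cite{Bluestein}. If $T$ is a power of two, each is also a product of $\log T$ butterfly layers.
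\item If $T$ is a power of two and $E\ge\log T$, there is a modulus $2^E<q<2^{O(E)}$ such that $\Z/q$ has a $T$-th root. Indeed, Linnik's theorem \cite{Linnik} gives an odd prime $p\equiv1\pmod T$ with $p=T^{O(1)}$. Take for $q$ a power of $p$, and for $\omega$ an element of order $T$ in the cyclic group $(\Z/q)^\times$.
\end{enumerate}

\section{Chinese Remaindering}
\label{sec:crt}

Our goal in this section is to convert between an integer and its residues in logarithmic depth and almost linear size. Both directions reduce to one linear map, which comes from the product tree of the moduli. We first find a shallow factorization of this map and then apply it to the two conversions.

\paragraph{Layered Programs.} A \emph{layered program} of width $W$ and depth $\Delta$ for a matrix is a factorization into $\Delta$ matrices. Each factor has at most $W$ rows and columns, and at most two nonzero entries in every row and every column. Transposing such a program gives a program for the transposed matrix. The next lemma is a direct use of the staging technique of \cite{ACDGGJ}.

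\begin{lemma}\label{lem:layered}
Let $\log q=O(h^2)$. A layered program over $\Z/q$ of width $W$ and depth $O(h)$ can be applied to a vector in size $Wh^{O(1)}$ and depth $O(h)$.
\end{lemma}
\begin{proof}
Group the layers into stages of $\ceil{\log h}$ layers. The product of the factors in a stage has fewer than $2h$ nonzero entries per row. Compute each output of the stage on its own, as a linear combination of the inputs of the stage. By (F1) and (F3), this takes size $h^{O(1)}$ and depth $O(\log h)$. There are $O(h/\log h)$ stages.
\end{proof}

\paragraph{Tree Matrices.} Take a complete binary tree of height $t$, with the leaves at height $0$. Each non-root node $v$ at height $i$ carries a fixed \emph{label} $C_v\in A[w]$ of degree less than $2^i$. For a leaf $\ell$, let $B_\ell$ be the product of the labels on the path from $\ell$ to the root. Then $\deg B_\ell<2^t$. The \emph{tree matrix} is the $2^t\times2^t$ matrix that sends $(a_\ell)$ to the coefficients of $\sum_\ell a_\ell B_\ell$.

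\begin{lemma}\label{lem:tree}
Let $h\ge2$, let $\rho$ be the power of two in $[h,2h)$, and let $r\ge\log(2h)$ be an integer. Suppose that $A$ has a $4^h$-th root. For integers $\lambda\ge1$ and $1\le t\le\min(h,r^\lambda)$, every tree matrix of height $t$ over $A$ has a layered program of width at most $2^t\rho^{\lambda r}$ and depth at most $8\lambda t$.
\end{lemma}
\begin{proof}
We use induction on $\lambda$. If $t\le r$, make $2^t$ copies of each input and form the linear combinations by binary trees. This has width $4^t\le2^t\rho^r$ and depth $2t$.

Now let $t>r$, so that $\lambda\ge2$. Put $s=\min(r,\ceil{t/r})$ and write $t=t_1+\dots+t_s$ with parts as equal as possible. Then $1\le t_j\le r^{\lambda-1}$. Also $s\le2t/r$, so $s\log\rho\le2t$. Put $H_j=t_1+\dots+t_j$ and $K_j=2^{t_j}$.

\ppart{Construction.} Introduce variables $w_1,\dots,w_s$, with $w_j$ standing for $w^{2^{H_{j-1}}}$. Let $v$ have height $i\in[H_{j-1},H_j)$. Writing exponents in mixed radix turns $C_v$ into a polynomial $\hat C_v(w_1,\dots,w_j)$ with
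\[
\deg_{w_l}\hat C_v<K_l\quad(l<j),\qquad \deg_{w_j}\hat C_v<2^{i-H_{j-1}}.
\]
For a node $u$, let $Z_u=\sum_\ell a_\ell\prod_v\hat C_v$. The sum is over the leaves $\ell$ under $u$, and the product is over the path from $\ell$ to $u$, excluding $u$. Each product has at most $\rho$ factors, so $\deg_{w_j}Z_u<\rho K_j$. Since $\rho K_j$ divides $4^h$, the ring has a $\rho K_j$-th root. Let $\Omega_j$ be the set of its powers.

After stage $j$, we hold the values of $Z_u$ on $\Omega_1\times\dots\times\Omega_j$ for all $u$ at height $H_j$. For $j=0$ these are the inputs. To carry out stage $j$, fix a node $u$ at height $H_j$ and a point $\vec\omega\in\Omega_1\times\dots\times\Omega_{j-1}$. Then
\[
Z_u(\vec\omega,w_j)=\sum_{u'}Z_{u'}(\vec\omega)\prod_v\hat C_v(\vec\omega,w_j),
\]
where $u'$ ranges over the descendants of $u$ at height $H_{j-1}$, and $v$ over the path from $u'$ to $u$, excluding $u$. This is a tree matrix of height $t_j$ in the variable $w_j$, applied to $K_j$ stored values. We apply the program given by induction and then evaluate the result on $\Omega_j$ by an FFT. Different pairs $(u,\vec\omega)$ read disjoint sets of stored values, so their programs run side by side.

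After stage $s$, inverse FFTs in all the variables give the coefficients of $Z_{\mathrm{root}}$. Substituting $w_j=w^{2^{H_{j-1}}}$ gives $\sum_\ell a_\ell B_\ell$. A coefficient of this polynomial is a sum of at most $\rho^s$ coefficients of $Z_{\mathrm{root}}$. Indeed, once the exponents of $w$ and of $w_1,\dots,w_{j-1}$ are fixed, the exponent of $w_j$ is determined modulo $K_j$. These sums are disjoint, and we form them by binary trees.

\ppart{Width.} Stage $j$ makes $\rho^{j-1}2^t/K_j$ recursive calls, each of width at most $K_j\rho^{(\lambda-1)r}$. The other layers have width at most $2^t\rho^s$. Since $j\le s\le r$, the width is at most $2^t\rho^{\lambda r}$.

\ppart{Depth.} The recursive calls contribute at most $8(\lambda-1)t$. The forward FFTs contribute $t+s\log\rho\le3t$, and so do the inverse FFTs. The final sums contribute $s\log\rho\le2t$. The total is at most $8\lambda t$.
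\end{proof}

\paragraph{\textsc{CRT-Stages}.} We recover an integer from its residues with a tree matrix, and we compute the residues with the transposed matrix.

\begin{theorem}\label{thm:crt}
Fix $\epsilon>0$. Let $N=2^h$, and let $p_1,\dots,p_N\le N^{O(1)}$ be distinct primes with product $P$. The map $X\mapsto(X\bmod p_\ell)_{\ell\le N}$ on $0\le X<P$ and its inverse both have circuits of size $O(N2^{h^\epsilon})$ and depth $O(h)$.
\end{theorem}
\begin{proof}
Choose $b=O(h)$ with all $p_\ell<2^b$, and place the primes at the leaves of a tree of height $h$. Let the coefficients of $C_v$ be the base-$2^b$ digits of the product of the primes under the sibling of $v$. Then
\[
B_\ell(2^b)=P/p_\ell,\qquad B_\ell(1)\le\prod_{i<h}2^{b+i}\le2^{h(b+h)}.
\]
Let $\mathbf B$ be the resulting tree matrix over $\Z$. Its entries are nonnegative. Put $E=h(b+h)+b+2$. On vectors with entries in $[0,2^E)$, both $\mathbf B$ and $\mathbf B^{\mathsf T}$ produce entries in $[0,2^{3E})$. So we may compute modulo a number $q>2^{3E}$ from (F5), with $T=4^h$.

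Apply Lemma~\ref{lem:tree} with $\lambda=\ceil{2/\epsilon}$ and $r=\ceil{h^{1/\lambda}}$, and then Lemma~\ref{lem:layered}. We can thus multiply by $\mathbf B$ or $\mathbf B^{\mathsf T}$ in depth $O(h)$ and size $N2^{O(h^{\epsilon/2}\log h)}=O(N2^{h^\epsilon})$. The remaining operations below take size $Nh^{O(1)}$ and depth $O(h)$, by (F1) and (F3).

\ppart{From residues.} Compute $a_\ell=X\cdot(P/p_\ell)^{-1}\bmod p_\ell$. Then
\[
\sum_i(\mathbf Ba)_i\,2^{bi}=\sum_\ell a_\ell\,P/p_\ell\equiv X\pmod P.
\]
Form the left side by packing, and reduce it modulo $P$.

\ppart{To residues.} One multiplication by a constant gives a dyadic $\psi$ with $|\psi-X/P|\le2^{-bN-E}$. For $0\le i<N$, let $U_i=\floor{2^{bi+E}\psi}\bmod2^E$, which is a window of the bits of $\psi$. Modulo $1$, the number $2^{-E}U_i$ is within $2^{1-E}$ of $2^{bi}X/P$. The entries of $\mathbf B$ are integers. Hence, modulo $1$, the number $2^{-E}(\mathbf B^{\mathsf T}U)_\ell$ is within
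\[
2^{h(b+h)+1-E}=2^{-b-1}<1/(2p_\ell)
\]
of $B_\ell(2^b)X/P=X/p_\ell$. So the integer nearest to $p_\ell2^{-E}(\mathbf B^{\mathsf T}U)_\ell$ is congruent to $X$ modulo $p_\ell$.
\end{proof}

\section{Reciprocal}
\label{sec:recip}

Let $x\in[1/2,1)$ be given in binary. For $m\ge2$, we say that $y$ is \emph{$m$-accurate} if $|1-xy|\le2^{-m}$ and $2^{m+2}y$ is an integer. Such a $y$ lies in $(0,4)$. If $|1-xy|\le2^{-m-1}$, then any approximation of $y$ with error at most $2^{-m-2}$ becomes $m$-accurate when truncated to $m+2$ fractional bits.

In this section, we compute an $n$-accurate reciprocal in size $\Ot(n)$ and depth $O(\log n)$. There are two stages, \textsc{Recip-CRT} and \textsc{Recip-Ring}. Both evaluate the following form of Newton's iteration, in which the iterates are never rounded.

\begin{lemma}\label{lem:newton}
Let $m\ge1$. Suppose that the real numbers $y_0,x_1,x_2,\dots$ satisfy $|1-xy_0|\le2^{-m-1}$ and $|x_j-x|\le2^{-m2^j-4}$. Define
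\begin{equation}\label{eq:newton}
y_j=y_{j-1}(2-x_jy_{j-1}).
\end{equation}
Then $|1-xy_j|\le2^{-m2^j-1}$ for all $j\ge0$.
\end{lemma}
\begin{proof}
With $e_j=1-xy_j$, we have $e_j=e_{j-1}^2+(x_j-x)\,xy_{j-1}^2$. By induction $|e_{j-1}|\le1/4$, so $xy_{j-1}^2=(1-e_{j-1})^2/x<4$. Each of the two terms is therefore at most $2^{-m2^j-2}$ in absolute value.
\end{proof}

\paragraph{\textsc{Recip-CRT}.} The first stage runs the whole iteration modulo each of many small primes.

\begin{lemma}\label{lem:recipcrt}
For every fixed $\epsilon>0$, an $m$-accurate reciprocal can be computed in size $O(m2^{\log^\epsilon m})$ and depth $O(\log m)$.
\end{lemma}
\begin{proof}
[Construction.] Let $y_0=3/2$ if $x<3/4$, and $y_0=1$ otherwise. Let $x_j$ be $x$ truncated to $2^j+4$ fractional bits, and put $\kappa=\ceil{\log m}$. Lemma~\ref{lem:newton}, with its parameter set to $1$, gives $|1-xy_\kappa|\le2^{-m-1}$.

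Put $s_j=(j+5)2^j-4$. Since $s_0=1$ and $s_j=2s_{j-1}+2^j+4$, the number $2^{s_j}y_j$ is an integer. In particular, $Y=2^{s_\kappa}y_\kappa$ is an integer in $[0,2^{s_\kappa+2})$. Let $N=O(m\log m)$ be the least power of two with $N\ge s_\kappa+2$, and take the first $N$ odd primes. Their product exceeds $2^N$.

Use Theorem~\ref{thm:crt}, with $\epsilon/2$, to reduce the integers $2y_0$ and $2^{2^j+4}x_j$ modulo all the primes. Multiplying by constants gives $y_0$ and the $x_j$ in each field $\Z/p$. Evaluate \eqref{eq:newton} in each field, multiply by $2^{s_\kappa}$, and recover $Y$ by Theorem~\ref{thm:crt}.

\ppart{Depth.} All conversions take depth $O(\log m)$. Within one field, divide the $\kappa$ steps into groups of $\ceil{\log\kappa}$. A group applies to its incoming value a polynomial of degree less than $2\kappa$, whose coefficients depend only on the $x_j$. We expand all these polynomials in parallel by schoolbook multiplication, in depth $O((\log\log m)^2)$. We then evaluate them one after another. By (F1) and (F2), each evaluation takes depth $O(\log\log m)$. There are $O(\log m/\log\log m)$ groups.

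\ppart{Size.} Each field needs $\log^{O(1)}m$ gates. There are $\kappa+2$ conversions, each of size $O(N2^{\log^{\epsilon/2}N})$.
\end{proof}

\paragraph{\textsc{Recip-Ring}.} The second stage turns an $(m+2)$-accurate reciprocal $y$ into an $mk$-accurate one, where
\[
\kappa=\ceil{\sqrt{\log m}\,},\qquad k=2^\kappa.
\]
Let $K$ be the least power of two with $K\ge8(\kappa+1)k$. Put
\[
b=K\ceil{\log m},\qquad c=2^b,\qquad \beta=1/c,
\]
and let $L=2^d-1$ be the least number of this form with $bL\ge2m$. Then $K$ and $b$ are $m^{o(1)}$, $bL=O(m)$, and $LK=O(m/\log m)$. For large $m$, it follows that
\begin{equation}\label{eq:params}
L>2K,\qquad (6LK)^K\le c,\qquad LbK=\Ot(mk),\qquad \log(bK)=O(\kappa).
\end{equation}

We compute in the ring
\[
R=\Z[z]/(f),\qquad f=z^L+cz-1.
\]
Since $L$ is odd, $f$ is strictly increasing on the real line. Its only real root $\theta$ satisfies
\[
0<\theta<\beta,\qquad \beta=\theta/(1-\theta^L).
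\]
Evaluation at $\theta$ is a ring homomorphism from $R$ to the reals.

We write an element of $R$ as $\alpha=\sum_{t<L}\alpha_tz^t$ and put $\|\alpha\|=2c\sum_t|\alpha_t|$. A polynomial of degree at most $2L-2$ is reduced modulo $f$ by one round of the rule $z^{L+i}=z^i-cz^{i+1}$. This multiplies the sum of the absolute values of its coefficients by at most $c+1$. Consequently, $\|\alpha\alpha'\|\le\|\alpha\|\,\|\alpha'\|$.

Figure~\ref{fig:ring} lists the three steps of the stage. Each step uses Lemma~\ref{lem:compose} from the appendix to substitute a fixed power series into a polynomial. With length $K'\le2K$ and coefficients of $B=O(bK)$ bits, one such \emph{composition} takes size $\Ot(K'B)$. By \eqref{eq:params}, its depth is $O(\kappa^2)=O(\log m)$. This depth bound is the reason for our choice of $\kappa$.

\begin{figure}[t]
\centering
\fbox{\begin{minipage}{0.93\textwidth}
\textsc{Recip-Ring}$(x,y)$
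\begin{enumerate}[itemsep=1pt,topsep=3pt]
\item Lift $y$ to $\eta_0\in R$ with $J=1$. \textbf{In parallel} for $j=1,\dots,\kappa$, lift $x$ to $\xi_j\in R$ with $J=2^j$.
\item Map $\eta_0,\xi_1,\dots,\xi_\kappa$ to their values at $L$ points.\\
\textbf{In parallel} at each point: \textbf{for} $j=1,\dots,\kappa$ \textbf{do} $\eta_j\gets\eta_{j-1}(2-\xi_j\eta_{j-1})$.\\
Recover $\eta_\kappa\in R$ from its values.
\item \textbf{Return} an approximation of $\eta_\kappa(\theta)$, truncated to $mk+2$ fractional bits.
\end{enumerate}
\end{minipage}}
\caption{The second stage. The three steps are Lemmas~\ref{lem:lift}, \ref{lem:iterate} and~\ref{lem:back}.}
\label{fig:ring}
\end{figure}

\step{Step 1. Lift from Binary to the Ring.} We substitute $\theta/(1-\theta^L)$ for $\beta$ in the base-$c$ expansion of a number and truncate the resulting series. The norm of the lift must reflect its precision, so that the coarse inputs of the early Newton steps remain small.

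\begin{lemma}\label{lem:lift}
Let $J\le k$ be a power of two, and let $x'\in[0,4)$ be given in binary. In size $\Ot(mk)$ and depth $O(\log m)$, we can compute $\xi\in R$ with
\[
|\xi(\theta)-x'|\le2^{-mJ-4}\qquad\text{and}\qquad\|\xi\|\le c^{7J}.
\]
\end{lemma}
\begin{proof}
Write $x'=\sum_{t\ge0}a_t\beta^t$ with digits $0\le a_t<c$. Define nonnegative integers $\tilde a_T$ by
\begin{equation}\label{eq:lift}
\sum_{T\ge0}\tilde a_Tz^T=\sum_{t\ge0}a_t\Big(\frac z{1-z^L}\Big)^t.
\end{equation}
Let $\xi$ be the class of $\sum_{T<LJ}\tilde a_Tz^T$ in $R$.

\ppart{Error.} At $z=\theta$, the series \eqref{eq:lift} equals $x'$. Its coefficients are bounded by those of $c\sum_t(z/(1-z))^t=c(1-z)/(1-2z)$, so $\tilde a_T\le c2^T$. The error is therefore at most
\[
\sum_{T\ge LJ}c(2\beta)^T\le2^{b+1-(b-1)LJ}\le2^{-mJ-4}.
\]
The last inequality uses $m\le bL/2$ and $(b/2-1)L\ge b+5$.

\ppart{Norm.} We have $\tilde a_T=\sum_{t+sL=T}a_t\binom{t+s-1}s$. For $T<LJ$, there are at most $J$ terms, and each binomial coefficient is at most $(LJ)^{J-1}$. So $\tilde a_T\le c(LJ)^J\le c^2$ by \eqref{eq:params}. For $0\le t<L$, put $P_t(u)=\sum_{s<J}\tilde a_{t+sL}u^s$. Since $z^L=1-cz$ in $R$,
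\begin{equation}\label{eq:xi}
\xi=\sum_{t<L}z^tP_t(1-cz).
\end{equation}
The right side has degree at most $2L-2$. The absolute values of its coefficients sum to at most $LJc^2(c+1)^{J-1}$. Hence $\|\xi\|\le2c\cdot LJc^2(c+1)^J\le c^{5+2J}\le c^{7J}$.

\ppart{Size and depth.} Grouping the exponents in \eqref{eq:lift} by their residue modulo $L$ gives
\[
P_t(u)=(1-u)^{-t}\sum_{s<J}a_{t+sL}\big(u(1-u)^{-L}\big)^s\ \bmod u^J.
\]
So $P_t$ is obtained by one composition and one multiplication by a fixed series. A second composition gives $P_t(1-v)=\sum_{s<J}e_{t,s}v^s$. As $|e_{t,s}|\le2^Jc^2\le c^3$, all of this can be done modulo $c^4$. We treat the $L$ values of $t$ in parallel. The coefficient of $z^T$ on the right side of \eqref{eq:xi} is $\sum_se_{T-s,s}c^s$, which we form by packing. One round of reduction modulo $f$ gives $\xi$. The size is $\Ot(LJb)$ and the depth is $O(\kappa^2)$.
\end{proof}

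\step{Step 2. Iterate at Single Points.} Modulo a power of $c$, the ring $R$ turns out to be a ring of cyclic convolutions. This lets us run all $\kappa$ Newton steps between one forward and one inverse DFT.

\begin{lemma}\label{lem:iterate}
Suppose that $\eta_0,\xi_1,\dots,\xi_\kappa\in R$ satisfy $\|\eta_0\|\le c^7$ and $\|\xi_j\|\le c^{7\cdot2^j}$. Define $\eta_j=\eta_{j-1}(2-\xi_j\eta_{j-1})$. Then $\|\eta_\kappa\|\le c^K$, and $\eta_\kappa$ can be computed in size $\Ot(mk)$ and depth $O(\log m)$.
\end{lemma}
\begin{proof}
[Norm.] From $\|\eta_j\|\le2\|\eta_{j-1}\|+\|\xi_j\|\,\|\eta_{j-1}\|^2$, induction gives $\|\eta_j\|\le c^{8(j+1)2^j}$. Thus $\|\eta_\kappa\|\le c^K$. Every coefficient of $\eta_\kappa$ has absolute value below $c^K/2$. So it is enough to compute in $A[z]/(f)$, where $A=\Z/c^K$.

\ppart{Change of variable.} Let $\Z_2$ be the ring of $2$-adic integers. Because $L$ is odd, the series $\phi(v)=v(1-v)^{-1/L}$ lies in $v+v^2\Z_2[[v]]$. Its compositional inverse $\bar\phi$ lies there too. Put
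\[
g(z)=\phi(cz)/c,\qquad \bar g(w)=\bar\phi(cw)/c.
\]
These series are inverse to each other under composition. For every $t\ge0$, the power $g^t$ is $z^t$ times a series in $cz$ over $\Z_2$, and likewise for $\bar g$. Hence
\begin{equation}\label{eq:band}
g(z)^t/z^t\ \text{ and }\ \bar g(w)^t/w^t\ \text{ are polynomials of degree less than $K$ over $A$.}
\end{equation}
In particular, $w\mapsto g(z)$ is a ring isomorphism $A[w]\to A[z]$, with inverse $z\mapsto\bar g(w)$. It sends $w^L-1$ to
\[
\frac{z^L}{1-cz}-1=\frac f{1-cz}.
\]
The element $1-cz$ is a unit of $A[z]$, since $cz$ is nilpotent. Therefore
\begin{equation}\label{eq:iso}
A[z]/(f)\ \cong\ A[w]/(w^L-1).
\end{equation}

To apply \eqref{eq:iso} to $\alpha$, write $\alpha=\sum_iz^{iK}\alpha^{(i)}(z)$ with $\ceil{L/K}$ blocks of degree less than $K$. By \eqref{eq:band}, $\alpha^{(i)}(\bar g)$ has degree less than $2K$, so one composition of length $2K$ computes it exactly. Multiply it by the fixed polynomial $\bar g^{iK}/w^{iK}$ and shift it by $iK$ positions. At most three of these shifted products overlap at any position. Their sum is $\alpha(\bar g)$. It has degree at most $L+K-2$, so one round of reduction finishes the computation. The inverse map is computed in the same way, with $g$ and $f$ in place of $\bar g$ and $w^L-1$. Each direction takes size $\Ot((L/K)\cdot K\cdot bK)=\Ot(LbK)$ and depth $O(\kappa^2)$.

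\ppart{Evaluation points.} Let $S=A[\zeta]/(\chi)$, where $\chi$ is monic of degree $d$ and irreducible modulo $2$. This is a local ring with residue field $\mathbb F_{2^d}$, and it has $L2^{d(bK-1)}$ units. Let $\gamma\in S$ reduce to a generator of $\mathbb F_{2^d}^\times$, and put $\omega=\gamma^{2^{dbK}}$. Then $\omega^L=1$, and $\omega$ has the same residue as $\gamma$. So $\omega$ is an $L$-th root. Both $\chi$ and $\gamma$ can be found by search, as $d=O(\log m)$.

By (F4), the DFT embeds $A[w]/(w^L-1)$ in $S^L$. We map $\eta_0,\xi_1,\dots,\xi_\kappa$ to $S^L$, run the recurrence in each of the $L$ coordinates, and map $\eta_\kappa$ back.

\ppart{Size and depth.} A product of polynomials over $S$ is a product of bivariate integer polynomials, followed by reduction modulo $\chi$ and $c^K$. The reduction modulo $\chi$ applies a fixed matrix with $O(d^2)$ entries to each coefficient. By (F3) and (F4), each of the $\kappa+2$ DFTs takes size $\Ot(LbK)$ and depth $O(\log m)$. One multiplication in $S$ takes size $\Ot(bK)$ and depth $O(\log(dbK))=O(\kappa)$. So the recurrences take total size $\Ot(LbK)$ and depth $O(\kappa^2)$.
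\end{proof}

\step{Step 3. Return to Binary.} We now expand $\theta$ as a power series in $\beta$.

\begin{lemma}\label{lem:back}
Given $\alpha\in R$ with $\|\alpha\|\le c^K$, we can compute $\alpha(\theta)$ in binary with error at most $2^{-mk-2}$, in size $\Ot(mk)$ and depth $O(\log m)$.
\end{lemma}
\begin{proof}
[Error.] Let $G\in\Z[[U]]$ be the solution of $G=1-UG^L$. For $t\ge0$ and $i\ge1$, Lagrange inversion gives (see \cite[Section~5.4]{GKP})
\[
[U^i]G^t=(-1)^i\frac t{Li+t}\binom{Li+t}i.
\]
For $0\le t<L$ and $i\ge0$, this implies $|[U^i]G^t|\le(2eL)^i\le(6L)^i$. Since $6L\beta^L\le1/2$, the series $G$ converges absolutely at $U=\beta^L$. Its equation shows that $\beta G(\beta^L)$ is a real root of $f$, and hence equals $\theta$. Thus
\[
\alpha(\theta)=\sum_{t<L}\alpha_t\,\beta^t\,G(\beta^L)^t.
\]
Let $\tilde\alpha$ be the number obtained by replacing each $G^t$ with its truncation modulo $U^K$. Using $6L\le c$, we get
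\[
|\tilde\alpha-\alpha(\theta)|\le2(6L\beta^L)^K\sum_t|\alpha_t|\le\beta^{(L-2)K}\le2^{-mK}\le2^{-mk-2}.
\]

\ppart{Size and depth.} Write $\alpha_t=\sum_{s<K}\alpha_{t,s}c^s$ with $|\alpha_{t,s}|<c$. Set $\alpha_{t,s}=0$ when $t\notin[0,L)$. Grouping the terms by $\tau=t-s$ gives
\[
\tilde\alpha=\sum_{\tau=1-K}^{L-1}\beta^\tau V_\tau(\beta^L),\qquad
V_\tau=G^\tau\sum_{s<K}\alpha_{\tau+s,s}G^s\ \bmod U^K.
\]
Here $G^\tau\in\Z[[U]]$ also for negative $\tau$, because $G(0)=1$. Each coefficient of $V_\tau$ has absolute value at most $Kc(6L)^K\le c^2$. So one composition and one multiplication by a fixed series, both modulo $c^3$, determine $V_\tau$. There are fewer than $2L$ consecutive values of $\tau$, and we treat them in parallel. Each power of $\beta$ therefore occurs at most twice in the expression for $\tilde\alpha$, and we form the sum by packing. The size is $\Ot(LKb)$ and the depth is $O(\log m)$.
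\end{proof}

\begin{theorem}\label{thm:recip}
An $n$-accurate reciprocal can be computed in size $\Ot(n)$ and depth $O(\log n)$.
\end{theorem}
\begin{proof}
Choose the least $m$ such that $mk\ge n$, where $k=2^{\ceil{\sqrt{\log m}\,}}$. Then $mk=O(n)$. Lemma~\ref{lem:recipcrt} with $\epsilon=1/3$ gives an $(m+2)$-accurate $y$ in size $O(mk)$ and depth $O(\log m)$. Now run \textsc{Recip-Ring}. By Lemma~\ref{lem:lift},
\[
|1-x\eta_0(\theta)|\le2^{-m-2}+2^{-m-4}\le2^{-m-1},\qquad|\xi_j(\theta)-x|\le2^{-m2^j-4},
\]
and the norm hypotheses of Lemma~\ref{lem:iterate} hold. The real numbers $\eta_j(\theta)$ obey \eqref{eq:newton} with $x_j=\xi_j(\theta)$. Lemma~\ref{lem:newton} therefore gives $|1-x\eta_\kappa(\theta)|\le2^{-mk-1}$. Lemmas~\ref{lem:iterate} and~\ref{lem:back}, followed by truncation, produce an $mk$-accurate reciprocal, and hence an $n$-accurate one.
\end{proof}

\section{Division}
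\label{sec:div}

Theorem~\ref{thm:recip} already gives division in logarithmic depth and quasi-linear size. In this section, we lower the exponent of the logarithm in the size. We apply the theorem only at precision $n/\log^{O(1)}n$, where its size is $O(n)$. We gain the remaining precision with short stages based on ordinary DFTs. These stages and their geometric schedule follow the approach of \cite{Reif,RT}.

\paragraph{\textsc{Recip-FFT}.} This stage runs Newton's iteration on the polynomials whose coefficients are the digits of the operands.

\begin{lemma}\label{lem:fft}
Let $k=2^\kappa$ with $2\le k\le\log^{O(1)}m$. An $(m+2)$-accurate reciprocal can be turned into an $mk$-accurate one in size $O(k^7M(m))$ and depth $O(\log m)$.
\end{lemma}
\begin{proof}
[Construction.] Put $b=\ceil{\log(mk)}$ and $D=\ceil{(mk+4)/b}$. Let $X,Y_0\in\Z[w]$ have degree at most $D$ and coefficients in $[0,2^b)$. Choose them so that $X(2^{-b})$ is $x$ truncated to $bD$ fractional bits, and $Y_0(2^{-b})$ is the given reciprocal. Define $Y_j=Y_{j-1}(2-XY_{j-1})$. By Lemma~\ref{lem:newton}, $|1-xY_\kappa(2^{-b})|\le2^{-mk-1}$.

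The coefficient vectors of $X$ and $Y_0$ have $\ell_1$-norm at most $2^{2b}$. By induction, $\deg Y_j\le(2^{j+1}-1)D$, and the $\ell_1$-norm of $Y_j$ is at most $2^{(4b+1)2^j-2b-1}\le2^{5b2^j}$. Let $T$ be the power of two in $[2kD,4kD)$, and take $q$ from (F5) with $E=5bk+1$. Then $Y_\kappa$ is determined by its image in $(\Z/q)[w]/(w^T-1)$. Transform $X$ and $Y_0$, run the recurrence at each of the $T$ points, and transform back. Obtain $Y_\kappa(2^{-b})$ by packing, and truncate it.

\ppart{Size.} We have $T\log q=O(k^3m)$. The three DFTs take size $O(M(k^3m))$. The recurrences take size $O(\kappa TM(\log q))=O(\kappa M(k^3m))$. Packing adds $O(k)$ integers of $O(Tb)$ bits, in size $O(k^3m)$. The total is $O(k^7M(m))$.

\ppart{Depth.} The recurrences take depth $O(\kappa\log(bk))=O((\log\log m)^2)$. Everything else takes depth $O(\log m)$.
\end{proof}

\paragraph{\textsc{Div-Adaptive}.} We now choose the stage boundaries according to the allowed blow-up in size.

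\begin{theorem}\label{thm:main}
Let $1/\log\log n\le\epsilon\le1$. The quotient and remainder of two $n$-bit integers can be computed by a circuit of size $O(M(n)\log^\epsilon n)$ and depth $O(\log n\cdot\log(2/\epsilon))$. The hidden constants do not depend on $\epsilon$.
\end{theorem}
\begin{proof}
[Stages.] Let $C\ge1$ be a constant such that the size in Theorem~\ref{thm:recip} is $O(n\log^Cn)$. Put $\Lambda=\epsilon\log\log n$, and define
\[
\sigma_0=0,\qquad \kappa_i=1+\floor{(\Lambda+\sigma_i/2)/6},\qquad \sigma_{i+1}=\sigma_i+\kappa_i,\qquad m_i=\ceil{n/2^{\sigma_i}}+4.
\]
Let $t$ be the least index with $\sigma_t\ge C\log\log n$. Then $\sigma_t=O(\log\log n)$. Theorem~\ref{thm:recip} gives an $m_t$-accurate reciprocal in size $O(n)$. For $i=t-1,\dots,0$, apply Lemma~\ref{lem:fft} with $m=m_{i+1}-2$ and $k=2^{\kappa_i}$. The integer $mk$ is at least $n/2^{\sigma_i}+4$, so after truncation the result is $m_i$-accurate. The last stage thus yields an $(n+4)$-accurate reciprocal.

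\ppart{Size.} Since $M(n)/n$ is nondecreasing, stage $i$ has size
\[
O\big(2^{7\kappa_i-\sigma_{i+1}}M(n)\big)=O\big(2^{6\kappa_i-\sigma_i}M(n)\big)=O\big(2^{\Lambda-\sigma_i/2}M(n)\big).
\]
As $\sigma_i\ge i$, these sizes sum to $O(2^\Lambda M(n))=O(M(n)\log^\epsilon n)$.

\ppart{Depth.} We have $\sigma_{i+1}\ge\frac{13}{12}\sigma_i+\Lambda/6$, so $\sigma_i\ge(\Lambda/6)(13/12)^{i-1}$ for $i\ge1$. Hence $t=O(\log(2/\epsilon))$. Each stage has depth $O(\log n)$.

\ppart{Quotient and remainder.} Let the dividend be $u$ and the divisor be $v\ge1$, and let $\ell$ be the bit length of $v$. A parallel prefix circuit finds $2^{n-\ell}$ in size $O(n)$ and depth $O(\log n)$ \cite{Wegener}. Two multiplications then give $x=v2^{-\ell}\in[1/2,1)$ and $u'=u2^{-\ell}$. If $y$ is $(n+4)$-accurate for $x$, then
\[
|u'y-u/v|=(u/v)\,|1-xy|<1.
\]
So the quotient differs from $\floor{u'y}$ by at most one. We compute the remainders for the three candidates and select the one that lies in $[0,v)$. These operations add size $O(M(n))$ and depth $O(\log n)$.
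\end{proof}

\begin{corollary}\label{cor:main}
Division of $n$-bit integers has P-uniform circuits with $(i)$ depth $O(\log n)$ and size $O(M(n)\log^\epsilon n)$, for any fixed $\epsilon>0$ \textup{(\textsc{Div-D})}; and $(ii)$ size $O(M(n))$ and depth $O(\log n\log\log\log n)$ \textup{(\textsc{Div-S})}. In particular, depth $O(\log n)$ and size $O(n\log^{1+\epsilon}n)$ are attainable together for any fixed $\epsilon>0$.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:main} with a constant $\epsilon$ for $(i)$, and with $\epsilon=1/\log\log n$ for $(ii)$. For the last claim, use $(i)$ with $\epsilon/2$ and $M(n)=n\log n\log\log n$.
\end{proof}

\section{Conclusion}

We have shown that division, like the other three basic operations, has circuits of logarithmic depth and quasi-linear size. The construction evaluates long runs of Newton's iteration at single points, and it synchronizes only a constant number of times between runs. Any smaller logarithmic-depth multiplier that meets our assumptions on $M$ improves the bounds accordingly.

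Several problems remain open. (1) Remove the factor $\log^\epsilon n$ from the size of \textsc{Div-D}, or equivalently the factor $\log\log\log n$ from the depth of \textsc{Div-S}. (2) Perform Chinese remaindering with small primes in logarithmic depth and quasi-linear size. (3) Multiply many integers of total length $n$ within the same bounds. (4) Determine whether our circuits can be made logspace-uniform.

\section{Appendix}

\subsection{Composition with a Fixed Power Series}

The following algorithm is due to Kinoshita and Li \cite{KL}. We repeat it because we need its Boolean size and depth.

\begin{lemma}\label{lem:compose}
Let $K$ be a power of two, let $B\ge\log(2K)$, and fix $g\in(\Z/2^B)[[u]]$. For polynomials $\Pi$ of degree less than $K$, the map $\Pi\mapsto\Pi(g)\bmod u^K$ has a circuit of size $O(M(KB)\log(2K))$ and depth $O(\log(2K)\log(2KB))$.
\end{lemma}
\begin{proof}
[Construction.] Put $Q_0=1-yg(u)$ and define $Q_{i+1}(u^2,y)=Q_i(u,y)Q_i(-u,y)$. Each $Q_i$ is a fixed polynomial in $y$ of degree at most $2^i$, with $Q_i(u,0)=1$. Let $F_i=\Pi(1/y)/Q_i(u,y)$, expanded as a Laurent series in $y$. The coefficient of $y^0$ in $F_0$ is $\Pi(g)$, and
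\[
F_i(u,y)=Q_i(-u,y)\,F_{i+1}(u^2,y).
\]
Let $W_i$ be the array of the coefficients of $u^ay^{-e}$ in $F_i$, for $0\le a<K/2^i$ and $0\le e<2^i$. Then $W_0$ is the required output. The array $W_{\log K}$ is read from the product of $\Pi(1/y)$ with the fixed polynomial $Q_{\log K}(0,y)^{-1}\bmod y^K$. By the displayed identity, $W_i$ is read from the product of $W_{i+1}$, with $u$ replaced by $u^2$, and the fixed polynomial $Q_i(-u,y)\bmod u^{K/2^i}$.

\ppart{Size and depth.} There are $\log(2K)$ products in sequence. In each of them, the exponents lie in a box of $O(K)$ points. The bounds follow from (F3).
\end{proof}

\end{document}
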